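\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defn}[prop]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathbb S^3}
\newcommand{\ee}{\mathbf e}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\mld}{MLD}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Exponential mixing and slow Young towers]{Exponential Mixing and Young Towers with Arbitrarily Slow Tails}
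\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Young's theorem on recurrence times and rates of mixing has no converse for general nonuniformly hyperbolic diffeomorphisms. For every finite $r$ and every sequence $\alpha_n\to0$, we construct a $C^r$ diffeomorphism of a closed manifold with a hyperbolic SRB measure that is exponentially mixing of all orders and has exponential maximal large deviations, while the return time of every Young tower satisfies $\sum_{j\ge n}\Leb\{R>j\}\ge\alpha_n$ for all large $n$. Entrance times to Pesin blocks are equally slow.
\end{abstract}

\maketitle

\section{Introduction}

The standard route from nonuniform hyperbolicity to statistical properties goes through the towers of Young \cite{Y98,Y99}. Let $f\colon M\to M$ preserve an SRB measure $\mu$. For observables $\varphi,\psi$, consider the \emph{correlations} $\int\varphi\,(\psi\circ f^n)\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu$ and the \emph{maximal large deviations}
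\[
\mld(\varphi,\varepsilon,n)=\mu\Big(\sup_{k\ge n}\Big|\frac1k\sum_{j=0}^{k-1}\varphi\circ f^j-\int\varphi\,d\mu\Big|>\varepsilon\Big).
\]
\begin{itemize}
\item[(1)] If $(f,\mu)$ is modelled by an aperiodic Young tower whose return time $R$ has exponential tails, then correlations of H\"older observables decay exponentially. Tails $O(n^{-(\beta+1)})$ give the rate $O(n^{-\beta})$.
\end{itemize}
Alves, Freitas, Luzzatto and Vaienti \cite[Section~1]{AFLV} asked whether this method has intrinsic limits. Can a system have good statistical properties and yet admit no tower that accounts for them?

\subsection*{Converse results under expansion or domination}
For several large classes of systems the answer is essentially no.
\begin{itemize}
\item[(2)] For nonuniformly expanding maps, sufficiently fast polynomial decay, or stretched exponential decay, of correlations against bounded observables yields a tower with tails of the same type \cite{AFLV}. The polynomial exponent was improved by Bunimovich and Su \cite{BS}.
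\item[(3)] For partially hyperbolic sets $E^s\oplus E^{cu}$ with positive exponents along $E^{cu}$, Alves and Matias \cite[Theorem~A]{AM} obtain a tower whose tails match the maximal large deviations of H\"older observables. Alves, Matias and Melbourne \cite{AMM} derive these deviations, and hence the tower, from decay of correlations against bounded observables that are constant along stable leaves.
\end{itemize}
Some evidence points the same way without domination. Every hyperbolic SRB measure of a $C^{1+\eta}$ surface diffeomorphism lifts to a Young tower \cite{CLP}. In any dimension, the strong positive recurrence of Buzzi, Crovisier and Sarig \cite{BCS} gives exponential mixing together with exponential tails for entrance times to Pesin blocks. Extending the converse theory to nonuniformly hyperbolic diffeomorphisms is described in \cite{AMM} as a longstanding problem.

\subsection*{General nonuniformly hyperbolic diffeomorphisms}
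We prove that there is no general converse to (1), whatever loss of rate is allowed.
\begin{itemize}
\item[(4)] For every finite $r$ there are $C^r$ diffeomorphisms with a hyperbolic SRB measure that is exponentially mixing of all orders and has exponential maximal large deviations, but for which the sums $\sum_{j\ge n}\Leb\{R>j\}$ decay more slowly than a prescribed sequence, for \emph{every} Young tower.
\end{itemize}
So the systems asked about in \cite{AFLV} exist, even among diffeomorphisms of closed manifolds without zero exponents. Moreover, partial hyperbolicity cannot be removed from \cite[Theorem~A]{AM}, which is implication $(3'')$ in \cite{AMM}.

\subsection*{The mechanism}
We first build a skew product which, at rare moments, multiplies an unstable direction by an extremely small factor $\rho$. The variable $\log\rho$ is integrable, but barely so. A fast chaotic coordinate acts as noise and makes the system forget these collapses long before the derivative has recovered from them.

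This model has critical points. To turn it into a diffeomorphism we add a strongly contracted coordinate and use a nonlinear version of the identity
\[
\begin{pmatrix}\rho&1\\ \rho-1&1\end{pmatrix}
=\begin{pmatrix}1&0\\ 1-\rho^{-1}&1\end{pmatrix}
\begin{pmatrix}\rho&0\\0&\rho^{-1}\end{pmatrix}
\begin{pmatrix}1&\rho^{-1}\\0&1\end{pmatrix}.
\]
The left side stays bounded and invertible as $\rho\to0$. The dynamics carries the first triangular factor into the future and the second into the past. There they become so small that they can be cancelled by $C^r$-small perturbations. Geometrically, each collapse becomes a very flat near-tangency between stable and unstable manifolds.

Several ingredients have precedents. Aligning Oseledets directions by small perturbations is the idea behind the linear cocycles of Bocker-Neto and Viana \cite{BV} and of Wang and You \cite{WY}. Smooth limits of conjugates by diverging conjugacies go back to Anosov and Katok \cite{AK}. Lemma~\ref{lem:noise} is an elementary instance of Tsujii's transversality mechanism \cite{T,AGT}. The last part of Section~\ref{sec:stat} is a standard pair argument in the style of Dolgopyat \cite{D}.

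\bigskip
The results are stated in Section~\ref{sec:state}. Section~\ref{sec:mark} selects the collapse times, and Section~\ref{sec:model} defines the model. The diffeomorphism is constructed in Section~\ref{sec:real}, and its statistical properties are proved in Section~\ref{sec:stat}. Section~\ref{sec:srb} treats the SRB property and Section~\ref{sec:slow} the lower bounds. Appendix~\ref{sec:app} lists the properties of Young towers that we use.

\section{Statement of the main results}\label{sec:state}

An ergodic measure is \emph{hyperbolic} if it has no zero Lyapunov exponent. It is \emph{SRB} if it has a positive exponent and absolutely continuous conditional measures on unstable manifolds. We write $J^uf^n=|\det Df^n|_{E^u}|$, where $E^u$ is the unstable Oseledets bundle, and $\T=\R/\Z$.

\begin{defn}
The system $(f,\mu)$ is \emph{exponentially mixing of all orders} if for every $\eta\in(0,1]$ and $p\ge2$ there are $C,c>0$ such that
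\[
\Big|\int\prod_{i=1}^p\varphi_i\circ f^{n_i}\,d\mu-\prod_{i=1}^p\int\varphi_i\,d\mu\Big|
\le Ce^{-c\min_i(n_{i+1}-n_i)}\prod_{i=1}^p\|\varphi_i\|_{C^\eta}
\]
for all $0\le n_1<\dots<n_p$ and all $\varphi_i\in C^\eta(M)$.
\end{defn}

\begin{thmx}\label{thm:A}
Let $r\ge2$ be an integer and let $\alpha_n>0$ be any sequence tending to zero. There are a $C^r$ diffeomorphism $f$ of $M=\Sp\times\Sp\times\T^3$ and an ergodic invariant probability measure $\mu$ with the following properties.
\begin{enumerate}[\rm(a)]
\item $\mu$ is a hyperbolic SRB measure. Its basin has full Lebesgue measure in a trapping region.
\item $(f,\mu)$ is exponentially mixing of all orders.
\item $\mld(\varphi,\varepsilon,n)$ decays exponentially in $n$, for every continuous $\varphi$ and every $\varepsilon>0$.
\item For every Young tower modelling $(f,\mu)$ and each of its unstable disks $\gamma$,
\[
\lim_{n\to\infty}\frac1{\alpha_n}\sum_{j\ge n}\Leb_\gamma\{R>j\}=\infty .
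\]
\end{enumerate}
\end{thmx}

The sum in (d) tends to zero for any tower, because $R$ is integrable. Thus (b) and (c) imply no bound on the tails beyond this trivial one. With $\alpha_n=1/\log(n+2)$, for example, no tower has $R\in L^p$ for any $p>1$.

The obstruction lies in the derivative of $f$, so it does not depend on the details of the definition of a tower.

\begin{thmx}\label{thm:B}
The system in Theorem~\ref{thm:A} can be chosen so that, in addition:
\begin{enumerate}[\rm(a)]
\item $\alpha_n^{-1}\mld(\log J^uf,\log2,n)\to\infty$.
\item If $P$ is a measurable set with $\inf\{J^uf^j(z):z\in P,\ j\ge0\}>0$, then
\[
\alpha_n^{-1}\,\mu\{z: f^jz\notin P\text{ for }0\le j\le n\}\to\infty .
\]
\end{enumerate}
\end{thmx}

Part (b) applies to every $(\chi,\varepsilon)$-Pesin block with $\varepsilon\le\chi$, in the terminology of \cite{BCS}. Hence exponential mixing does not imply exponential tails for Pesin blocks.

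Our examples are dissipative, and the construction requires $r<\infty$. We make no claim about $C^\infty$ diffeomorphisms, about surfaces, or about decay of correlations against the nonsmooth observables used in \cite{AMM}.

\subsection*{Constants}
Fix $r$ and $(\alpha_n)$, and put $K=4r+4$ and $\delta=10^{-5}/K$. The parameters of the construction are chosen in the following order:
\begin{enumerate}[(i)]
\item a small number $\zeta>0$;
\item a function $\tau$ and a large integer $m\ge1/\zeta$;
\item a large integer $Q\ge8(r+1)$;
\item a small number $\kappa\in(0,\zeta]$.
\end{enumerate}
In Sections~\ref{sec:mark}--\ref{sec:slow}, constants written $C$ or $C_1$ depend \emph{only on $r$}. Constants written $C_*$ or $c_*$ may depend on all the parameters. The values of $C$, $C_*$ and $c_*$ may change from line to line. For $l\ge1$, set
\[
J_l=Q2^l,\qquad t_l=(r+1)2^l .
\]

\section{A Sparse Family of Markers}\label{sec:mark}

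Choose integers $0=l_0<l_1<\cdots$ with $l_{k+1}\ge l_k+10$ and
\begin{equation}\label{eq:lk}
\alpha_n\le2^{-k}/k\quad\text{for all } n\ge l_k,\ k\ge1.
\end{equation}
For $l_{k-1}<l\le l_k$, put $p_l=\max\{2^{-J_l},\,\delta2^{-k}/J_{l_k}\}$. This sequence is nonincreasing. For $Q$ large,
\begin{equation}\label{eq:p}
\sum_lJ_lp_l\le3\delta,\qquad J_{l_k}p_{l_k}\ge\delta2^{-k},\qquad p_{l_k+1}\le p_{l_k}/100 .
\end{equation}
Let $T\theta=2\theta$ on $\T$ and $I_l=[\frac12-p_l,\frac12+p_l]$. We write $2I_l$ and $3I_l$ for the concentric dilates of $I_l$, and $|\cdot|$ for Lebesgue measure.

\begin{lemma}\label{lem:mark}
There are measurable sets $Z_1\supset Z_2\supset\cdots$ with $Z_l\subset I_l$ and $|Z_l|\ge p_l$ for which the following holds. Let $U_l\subset2I_l$ be the open $4^{-J_l}$-neighbourhood of $Z_l$, and let $d=\sum_iJ_i1_{U_i}$. Then
\begin{equation}\label{eq:sparse}
\sum_{s=1}^{J_l}d(T^s\theta)\le J_l/2\quad\text{for all }\theta\in U_l .
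\end{equation}
In particular, $U_l\cap T^{-s}U_l=\emptyset$ for $1\le s\le J_l$. Moreover, $\int d\le12\delta$ and
\begin{equation}\label{eq:pair}
|2I_i\cap T^{-s}(2I_l)|\le48\,p_ip_l\quad\text{for all } i,l,s\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
The function $D=\sum_iJ_i1_{3I_i}$ vanishes on $[-\frac14,\frac14]$, and $\int D\le18\delta$. Define
\[
Z_l=\Big\{\theta\in I_l:\sum_{s=1}^nD(T^s\theta)\le n/2\text{ for all }n\ge1\Big\}.
\]
Let $s_0$ be the least integer with $2^{s_0}p_l>\frac14$. Since $T(\frac12)=0$, we have $D\circ T^s=0$ on $I_l$ for $1\le s<s_0$. Also, $T^{s_0}$ maps $I_l$ affinely onto an arc of length in $(\frac12,1]$. By the maximal ergodic theorem, the points at which some Birkhoff average of $D$ exceeds $\frac12$ have measure at most $36\delta$. Hence $|Z_l|\ge(1-72\delta)|I_l|\ge p_l$.

Given $\theta\in U_l$, take $\theta'\in Z_l$ within distance $4^{-J_l}$. For $s\le J_l$ and $i\le l$, the points $T^s\theta$ and $T^s\theta'$ are within $2^{-J_l}\le p_i$. So $T^s\theta\in U_i$ implies $T^s\theta'\in3I_i$. This proves \eqref{eq:sparse} with $d$ replaced by
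\[
d_l=\sum_{i\le l}J_i1_{U_i}.
\]
It follows that none of the points $T^s\theta$ with $1\le s\le J_l$ lies in $U_l$. The $U_i$ are nested, so $d=d_l$ at these points, and \eqref{eq:sparse} follows. The bound on $\int d$ comes from \eqref{eq:p}.

If $2^{s+1}p_i\le\frac14$, the set in \eqref{eq:pair} is empty. Otherwise $2^{-s}<8p_i$, and its measure is at most $(4p_i+2^{-s})\,4p_l\le48p_ip_l$.
\end{proof}

\begin{cor}\label{cor:lin}
For all $\theta$, $n$ and $l$,
\begin{equation}\label{eq:lin}
\sum_{s=0}^{n-1}d_l(T^s\theta)\le3(n+J_l).
\end{equation}
If $T^s\theta\notin U_i$ whenever $0\le s<n$ and $n-s\le J_i$, then $\sum_{s=0}^{n-1}d(T^s\theta)\le3n$.
\end{cor}

\begin{proof}
Take the first $s$ with $d_l(T^s\theta)>0$, and the largest $i\le l$ with $T^s\theta\in U_i$. By \eqref{eq:sparse}, the block $[s,s+J_i]$ contributes at most $2J_i+J_i/2$. Repeat this after the end of the block. The resulting blocks are disjoint and lie in $[0,n+J_l)$, which gives \eqref{eq:lin}. Under the additional hypothesis they lie in $[0,n)$, whatever the value of $l$.
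\end{proof}

\section{The Singular Model}\label{sec:model}

\subsection{Deterministic noise}
Given a smooth function $\tau\colon\T\to\R^2$, let
\[
\cN g(\xi,x)=\frac1m\sum_{m\xi'=\xi}g(\xi',x-\tau(\xi'))
\]
be the transfer operator of $(\xi,x)\mapsto(m\xi,x+\tau(\xi))$ on $\T\times\T^2$.

\begin{lemma}\label{lem:noise}
For every $\zeta>0$ there is a smooth $\tau$ such that, for all large $m$, we have $\|\nabla\cN g\|_2\le\zeta\|\nabla g\|_2$ for all $g\in H^1(\T^3)$.
\end{lemma}

\begin{proof}
Since $\cN1=1$, we may assume that $\int g=0$ and $\|\nabla g\|_2=1$, so $\|g\|_2\le1$. The operator $\cN$ has norm one on $L^2$, commutes with $\nabla_x$, and satisfies
\begin{equation}\label{eq:N}
m\,\partial_\xi\cN g=\cN(\partial_\xi g-\tau'\cdot\nabla_xg).
\end{equation}

Fix a large $N$. Take a smooth partition of unity $\phi_0,\dots,\phi_N$ on $\T$ such that $\phi_1,\dots,\phi_N$ are supported in disjoint closed arcs of length at most $1/N$, and $\phi_0$ is supported in finitely many arcs of total length at most $1/N$. For large $m$, at most $2m/N$ of the preimages of any $\xi$ lie in the support of a given $\phi_i$. By the Cauchy--Schwarz inequality, $g_i=\cN(\phi_ig)$ satisfies
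\begin{equation}\label{eq:gi}
\|\nabla_xg_i\|_2^2\le\tfrac2N\|\phi_i\nabla_xg\|_2^2 .
\end{equation}

Choose $v_1,\dots,v_N\in\R^2$ with no three collinear. There is $c_N>0$ such that, for any $t\in\R$ and $k\in\R^2$, the inequality $|t+v_i\cdot k|<c_N|k|$ holds for at most two indices $i$. Given a large $\lambda_0$, choose $\tau$ with $\tau'=\lambda_0v_i$ on the support of $\phi_i$ for $1\le i\le N$. By \eqref{eq:N}, the function $(m\partial_\xi+\lambda_0v_i\cdot\nabla_x)g_i=\cN\partial_\xi(\phi_ig)$ has $L^2$ norm bounded in terms of $N$ alone.

Write $g_i=g_i'+g_i''$, where $g_i'$ contains the Fourier modes $(j,k)\in\Z\times\Z^2$ with $|mj+\lambda_0v_i\cdot k|<c_N\lambda_0|k|$. Then $\|\nabla_xg_i''\|_2=O_N(1/\lambda_0)$. Each mode occurs in at most two of the $g_i'$, so \eqref{eq:gi} gives $\|\sum_{i\ge1}\nabla_xg_i'\|_2^2\le4/N$. Using \eqref{eq:gi} for $i=0$, and \eqref{eq:N} once more, we get
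\[
\|\nabla_x\cN g\|_2\le4N^{-1/2}+O_N(1/\lambda_0),\qquad\|\partial_\xi\cN g\|_2\le(1+\|\tau'\|_\infty)/m .
\]
Now choose $N$, then $\lambda_0$, then $m$.
\end{proof}

\subsection{The base}
Let $V=\T\times\{|w|\le1\}\subset V'=\T\times\{|w|<2\}$, with $w\in\mathbb C$, be standardly embedded solid tori in $\Sp$. For $k\ge2$, the curve $\xi\mapsto(k\xi,\frac12e^{2\pi i\xi})$ is unknotted. By uniqueness of tubular neighbourhoods, there is a smooth diffeomorphism $\sigma_k$ of $\Sp$ which on $V'$ is a solenoid map
\[
\sigma_k(\xi,w)=\big(k\xi,\ \tfrac12e^{2\pi i\xi}+\kappa_kO_k(\xi)w\big),\qquad O_k(\xi)\in O(2),
\]
with $\kappa_k>0$ as small as we wish. We take $\kappa_k\le1/k$ so small that $\sigma_k(V')\subset\operatorname{int}V$ and the $\xi$-derivative of the second component is at most $4$.

Our base map is $\sigma=\sigma_2\times\sigma_m$ on $\Omega=\Sp\times\Sp$. Points of $\Omega$ are written $\omega=(a,b)$. In the solid tori, $\theta$ is the circle coordinate of $a$, and $b=(\xi,w)$. We abbreviate $\sigma_2a$ to $\sigma a$. Let $\PP$ be the SRB measure of $\sigma_2$ in $V$. It projects to Lebesgue measure in $\theta$.

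Extend $\tau(\xi)$ from $V$ to a smooth function $\tau(b)$ on $\Sp$. Regard $U_l$ as the open set $\{a\in V':\theta\in U_l\}$, either in $\Sp$ or in $\Omega$, and extend $d$ and $d_l$ by zero. Since $V'$ is forward invariant, \eqref{eq:sparse} and Corollary~\ref{cor:lin} hold along all orbits of $\sigma$.

\subsection{The collapses}
Mollifying indicator functions and cutting off in the disk variable, we obtain smooth functions $\chi_l,\chi_*\colon\Sp\to[0,1]$ of $a$ such that:
\begin{itemize}
\item $\chi_l$ has compact support in $U_l$. On $V$ it depends only on $\theta$, and it equals $1$ there if $\theta\in Z_l$.
\item $\chi_*$ has compact support in $U_1$ and equals $1$ on the support of every $\chi_l$.
\item For $k\le r+3$, $\|\chi_l\|_{C^k}\le C4^{kJ_l}$ and $\|\chi_*\|_{C^k}\le C4^{kJ_1}$.
\end{itemize}
Put $c_0=1$, $c_l=2^{-KJ_l}$ and
\[
\rho_l=1-\sum_{i=1}^l(c_{i-1}-c_i)\chi_i,\qquad 0\le l\le\infty .
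\]
For $i\ge2$ we have $c_{i-1}\|\chi_i\|_{C^r}\le C4^{-J_i}$, so $\rho_l\to\rho_\infty$ in $C^r$. Writing $d_\infty=d$, we also have
\begin{equation}\label{eq:rho}
\rho_l\ge2^{-Kd_l},\qquad0\le\rho_l-\rho_\infty\le c_l,\qquad\rho_\infty(a)=c_l\ \text{ if } a\in V,\ \theta\in Z_l\setminus U_{l+1}.
\end{equation}

Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, let $\lambda=(3+\sqrt5)/2$, and let $\ee$ be the eigenvector of $A$ for $\lambda$ with first coordinate $1$. Fix a smooth $u_*\colon\T\to[-1,1]$ with $|u_*'|\le1$ and $u_*'=1$ on $[0,\frac13]$. For $x=(x_1,x_2)\in\T^2$, and suppressing the dependence on $a$, define
\[
u_l(x)=-(1-\rho_l)u_*(x_1),\qquad h_l(x)=x+u_l(x)\ee,\qquad q_l(x)=1-(1-\rho_l)u_*'(x_1).
\]
Then $Dh_l\,\ee=q_l\ee$, and $Dh_l$ induces the identity on $\R^2/\R\ee$. Moreover, $\rho_l\le q_l\le2$, with $q_l=\rho_l$ when $x_1\in[0,\frac13]$. The map $h_l$ is a diffeomorphism of $\T^2$ whenever $\rho_l(a)>0$.

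The \emph{model of level $l$} acts on $X=\Omega\times\T^2\times\R$ by
\[
S_l(\omega,x,y)=\big(\sigma\omega,\ Ah_l(x)+\tau(b),\ \kappa y/q_l(x)\big).
\]
For $l<\infty$ it is a smooth diffeomorphism. The map $S_\infty$ is defined where $\rho_\infty>0$.

\subsection{Transfer operators}
When $b\in V$, the coordinates $(\xi,x)$ evolve under
\[
G_{l,a}(\xi,x)=(m\xi,\ Ah_l(x)+\tau(\xi)).
\]
Let $L_{l,a}$ be its transfer operator with respect to Lebesgue measure. Superscripts denote compositions along the orbit of $a$, so that $L^n_{l,a}=L_{l,\sigma^{n-1}a}\cdots L_{l,a}$.

The operator $g\mapsto(g/q_l)\circ(Ah_l)^{-1}$ has norm at most $C\rho_l^{-3}$ on $H^1$. Lemma~\ref{lem:noise} and the Poincar\'e inequality therefore give
\begin{equation}\label{eq:L1}
\|\nabla L_{l,a}g\|_2\le\zeta\,2^{C(1+d_l(a))}\Big(\|\nabla g\|_2+\Big|\int g\Big|\Big).
\end{equation}
By \eqref{eq:lin}, if $1\le l<\infty$ and $\int g=0$, then
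\begin{equation}\label{eq:Ln}
\|L^n_{l,a}g\|_2\le\zeta^n2^{C(n+J_l)}\|\nabla g\|_2 .
\end{equation}
Call $a$ \emph{quiet} if $\sigma^{-s}a\notin U_i$ for all $i$ and all $1\le s\le J_i$.

\begin{lemma}\label{lem:dens}
If $\zeta$ is small, then $g_a=\lim_nL^n_{\infty,\sigma^{-n}a}1$ exists in $L^2$ for $\PP$-almost every $a$. If $a$ is quiet, then $\|g_a-1\|_2\le\frac1{10}$.
\end{lemma}

\begin{proof}
The $n$-th increment of the sequence is $L^{n-1}_{\infty,\sigma^{1-n}a}(L_{\infty,\sigma^{-n}a}1-1)$. By \eqref{eq:L1}, its norm is at most $(2^{4C}\zeta)^n$ provided that $\sum_{s=1}^nd(\sigma^{-s}a)\le3n$. This holds for almost every $a$ and all large $n$, by the ergodic theorem. For quiet $a$ it holds for all $n$, by Corollary~\ref{cor:lin}. It suffices to take $2^{4C}\zeta\le\frac1{11}$.
\end{proof}

\section{Realisation by a Diffeomorphism}\label{sec:real}

Identify $M$ with $\Omega\times\T^2\times\R P^1\supset X$, and let $W=\{|y|\le1\}$. We use a product metric that is Euclidean in $(x,y)$ on $W$. The \emph{column} of level $l$ is
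\[
\cT_l=\bigcup_{j=-t_l}^{t_l+1}\sigma^jU_l .
\]
By Lemma~\ref{lem:mark}, the sets $\sigma^jU_l$ with $-t_l-1\le j\le t_l+2$ are pairwise disjoint.

To measure maps of $X$ we use the coordinate $v$ given by $y=\sinh v$, together with a fixed finite atlas of $\Omega$. Let $\Phi\colon X\to X$ be smooth and cover a map $\bar\Phi$ of $\Omega$. Define $\|\Phi\|_\omega$ as the least $N\ge1$ such that, at all points above $\omega$,
\[
|v\circ\Phi|\le|v|+\log N\qquad\text{and}\qquad|D^k\Phi|\le N^k\quad(1\le k\le r+1),
\]
with derivatives taken in the coordinates $(\omega,x,v)$. Put $\|\Phi\|=\sup_\omega\|\Phi\|_\omega$. By the chain rule,
\begin{equation}\label{eq:chain}
\|\Psi\circ\Phi\|_\omega\le C\|\Psi\|_{\bar\Phi\omega}\|\Phi\|_\omega .
\end{equation}

\begin{prop}\label{prop:real}
For $Q$ large and then $\kappa$ small, there are smooth diffeomorphisms $H_l$ of $X$ covering the identity, and a $C^r$ diffeomorphism $f$ of $M$ covering $\sigma$, with the following properties. Write $F_l=H_lS_lH_l^{-1}$.
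\begin{enumerate}[\rm(a)]
\item $H_0=\id$. For $l\ge1$, $H_l$ and $H_{l-1}$ differ only above a compact subset of $\cT_l$, and $\|H_l^{\pm1}\|\le2^{CJ_l}$.
\item $F_l\to f$ in $C^r(W)$, and $F_l$ is uniformly within $2^{-J_l}$ of $f$ on $W$.
\item The maps $F_l$ and $f$ send $W$ into its interior. On $W\cap\{b\in V\}$, their $(w,x,y)$-components have derivative at most $C$ in $(w,x,y)$, and at most $C+\|\tau'\|_\infty$ in $\xi$.
\end{enumerate}
\end{prop}

The proof occupies the next two subsections.

\subsection{Factorising a pair of shears}
Fix a smooth function $\varsigma$ supported in $[-2,2]$ with $\varsigma(y)=y$ on $[-1,1]$. For $1\le l\le\infty$, define a map covering the identity of $\Omega$ by
\[
B_l(x,y)=\big(x+\chi_*\,\varsigma(y+u_l(x))\,\ee,\ \ y+u_l(x)\big).
\]
This is a composition of two shears. It therefore extends to a $C^r$ diffeomorphism of $M$, \emph{even for $l=\infty$}. For $1\le l<\infty$, put
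\[
B_l^0(x,y)=\big(h_l(x),\,y/q_l(x)\big),\qquad B_l^+(x,y)=\big(x,\,y+u_l(h_l^{-1}x)\big),\qquad B_l^-=(B_l^+B_l^0)^{-1}B_l .
\]
For $l=0$, let all four maps be the identity. Thus
\begin{equation}\label{eq:fact}
B_l=B_l^+B_l^0B_l^-,\qquad S_l=S_0B_l^0 .
\end{equation}
Both $B_l$ and $B_l^+B_l^0$ send $(x,0)$ to $(h_l(x),u_l(x))$, and both have Jacobian $1$ in $(x,y)$. Hence
\begin{equation}\label{eq:tang}
B_l^-(x,0)=(x,0),\qquad\partial_y(y\circ B_l^-)(x,0)=1 .
\end{equation}
Let $\Delta_s(\omega,x,y)=(\omega,x,sy)$.

\begin{lemma}\label{lem:conj}
Let $0<s\le1$ and $1\le l<\infty$. Then $\|\Delta_s\|\le C$. If $\Phi$ is one of the maps
\[
\Delta_s(B_l^+)^{\pm1}\Delta_s^{-1},\qquad\Delta_s^{-1}(B_l^-)^{\pm1}\Delta_s,
\]
then $\|\Phi\|\le2^{CJ_l}$, and $\Phi$ moves the point $(x,y)$ by at most $2^{CJ_l}s(1+y^2)$.
\end{lemma}

\begin{proof}
Consider $v'=\operatorname{arsinh}(k_2\sinh v+k_3)$. Its partial derivatives in $(v,k_2,k_3)$ are polynomials in
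\[
k_2,\quad\tanh v',\quad\frac1{\cosh v'},\quad\frac{\sinh v}{\cosh v'},\quad\frac{\cosh v}{\cosh v'} .
\]
If $N^{-1}\le k_2\le N$ and $|k_3|\le N$, these quantities are at most $CN^2$. If $k_3=0$ and $k_2=s\le1$, the $v$-derivatives are polynomials in $\tanh v'$ and $s\cosh v/\cosh v'\le1$. This proves $\|\Delta_s\|\le C$.

Call a function on $X$ \emph{tame} if it and its derivatives in $(\omega,x,v)$ up to order $r+1$ are bounded by $2^{CJ_l}$. By the previous paragraph, a map $(x,y)\mapsto(x+k_1,k_2y+k_3)$ has norm at most $2^{CJ_l}$ whenever $k_2>0$ and $k_1,k_2,1/k_2,k_3$ are tame. Since $q_l\ge c_l$, the derivatives of $u_l$, $q_l^{\pm1}$ and $h_l^{\pm1}$ up to order $r+2$ are at most $2^{CJ_l}$. The conjugates of $(B_l^+)^{\pm1}$ translate $y$ by $\pm s\,u_l\circ h_l^{-1}$, so both claims hold for them.

Now write either of the maps $(B_l^-)^{\pm1}$ as $(x+k_1,Y)$, and put $k_2=Y/y$. For $|y|\ge10$ the term containing $\varsigma$ vanishes. There $k_1$ does not depend on $y$, and $Y$ equals, respectively,
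\[
q_l(h_l^{-1}x)\big(y+u_l(x)-u_l(h_l^{-1}x)\big)\qquad\text{or}\qquad y/q_l(x)+u_l(x)-u_l(h_lx).
\]
For $|y|\le10$ we have $k_2=\int_0^1\partial_yY(x,ty)\,dt$. Hence $k_1$ and $k_2$ are tame. By \eqref{eq:tang}, $k_1=0$ and $k_2=1$ on $\{y=0\}$. The functions $k_2$ of a map and of its inverse are reciprocal at corresponding points. So $k_2\ge2^{-CJ_l}$, and $1/k_2$ is tame too.

The conjugated map is $(x+k_1\circ\Delta_s,\ (k_2\circ\Delta_s)\,y)$. Its coefficients are tame because $\|\Delta_s\|\le C$. Finally, $|k_1\circ\Delta_s|+|k_2\circ\Delta_s-1|\le2^{CJ_l}s|y|$, which bounds the displacement.
\end{proof}

\subsection{The conjugacies}
\begin{proof}[Proof of Proposition~\ref{prop:real}]
For $0\le j\le t_l$, define
\[
\Theta_l=\begin{cases}
S_l^{-j}\,B_{l-1}^-(B_l^-)^{-1}\,S_l^j&\text{above }\sigma^{-j}U_l,\\[2pt]
S_l^jS_0\,(B_{l-1}^+)^{-1}B_l^+\,S_0^{-1}S_l^{-j}&\text{above }\sigma^{j+1}U_l,
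\end{cases}
\]
and let $\Theta_l=\id$ elsewhere. The maps $B_l^\pm$ and $B_{l-1}^\pm$ differ only above a compact subset of $U_l$, so $\Theta_l$ is a smooth diffeomorphism. Set $H_l=H_{l-1}\Theta_l$.

\smallskip
\emph{Step 1: bounds.} Write $S_l=\Delta_\kappa\bar S_l$. The map $\bar S_l$ does not depend on $\kappa$ and commutes with every $\Delta_s$. The number $\Lambda=\max\|\bar S_0^{\pm1}\|$ does not depend on $Q$, so we may assume $\Lambda^{r+1}\le2^Q$.

If $i\le l$ is the largest index with $\omega\in U_i$, then $\rho_l=\rho_i$ near $\omega$. If there is no such index, then $\rho_l=1$ near $\omega$. Hence $\|(B_l^0)^{\pm1}\|_\omega\le2^{C(1+d_l(\omega))}$. By \eqref{eq:chain} and \eqref{eq:lin},
\[
\|\bar S_l^{\pm j}\|\le\Lambda^{t_l}2^{C(t_l+J_l)}\le2^{CJ_l}\qquad(0\le j\le t_l).
\]
In the formula for $\Theta_l$, move the powers of $\Delta_\kappa$ next to the maps $B^\pm$. Lemma~\ref{lem:conj} then gives $\|\Theta_l^{\pm1}\|\le2^{CJ_l}$, uniformly in $\kappa$. Since $\sum_{i\le l}J_i\le2J_l$, this proves (a). It also gives $\|F_l\|\le2^{CJ_l}$.

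\smallskip
\emph{Step 2: comparison of $F_l$ and $F_{l-1}$.} The $U_l$ are nested. So, by induction, $H_l=(B_l^-)^{-1}$ above $U_l$ and $H_l=S_0B_l^+S_0^{-1}$ above $\sigma U_l$. By \eqref{eq:fact},
\[
F_l=S_0B_l\quad\text{and}\quad F_{l-1}=S_0B_{l-1}\qquad\text{above }U_l .
\]
Outside $U_l$ we have $S_l=S_{l-1}$ and $B_l=B_{l-1}$. There $\Theta_l$ commutes with $S_l$ by its definition, except on entering and on leaving the column. Hence $F_l=F_{l-1}$ outside $U_l$, with the two exceptions
\[
F_l=\begin{cases}
H_{l-1}\,\Theta_lS_{l-1}\,H_{l-1}^{-1}&\text{above }\sigma^{-t_l-1}U_l,\\[2pt]
H_{l-1}\,S_{l-1}\Theta_l^{-1}\,H_{l-1}^{-1}&\text{above }\sigma^{t_l+1}U_l .
\end{cases}
\]
Let $E_l$ be the fibrewise difference $F_l-F_{l-1}$ above these two sets, and zero elsewhere. It is smooth, and
\begin{equation}\label{eq:F}
F_l=S_0B_l+E_1+\dots+E_l .
\end{equation}

\smallskip
\emph{Step 3: the errors are small.} Let $W_2=\{|y|\le2\}$. In the two exceptional formulas, $\Theta_l$ is evaluated with $j=t_l$. The conjugates of the maps $B^\pm$ occurring in it are therefore those of Lemma~\ref{lem:conj} with $s\le\kappa^{t_l}$. Replacing these conjugates by the identity turns $F_l$ into $F_{l-1}$.

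Each of the boundedly many factors involved has norm at most $2^{CJ_l}$. So, starting from $W_2$, all intermediate points satisfy $|y|\le2^{CJ_l}$. On this region the factors are $2^{CJ_l}$-Lipschitz in $(x,y)$. It follows that
\[
\|E_l\|_{C^0(W_2)}\le2^{CJ_l}\kappa^{t_l},\qquad\|E_l\|_{C^{r+1}(W_2)}\le2^{CJ_l},
\]
where for small $\kappa$ we regard $E_l$ as $\R^3$-valued. The interpolation inequality $\|E\|_{C^r}\le C\|E\|_{C^0}^{1/(r+1)}\|E\|_{C^{r+1}}^{r/(r+1)}$ now yields
\begin{equation}\label{eq:E}
\|E_l\|_{C^r(W_2)}\le(2^{CQ}\kappa)^{2^l}.
\end{equation}
Thus $E=\sum_{l\ge1}E_l$ converges in $C^r(W_2)$. Its norm is $O(\kappa^2)$ as $\kappa\to0$ with $Q$ fixed.

\smallskip
\emph{Step 4: the limit.} Let $\phi(y)$ be a bump function equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Define
\[
f=S_0\circ\big(B_\infty+\phi\cdot\operatorname{diag}(A,\kappa)^{-1}E\big).
\]
The map $S_0$ extends to a diffeomorphism of $M$. The map in brackets is $O(\kappa)$-close in $C^1$ to the diffeomorphism $B_\infty$, which does not depend on $\kappa$. So $f$ is a $C^r$ diffeomorphism for small $\kappa$, and $f=S_0B_\infty+E$ on $W$.

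Parts (b) and (c) follow from \eqref{eq:F}, \eqref{eq:E} and \eqref{eq:rho}. Indeed, $B_l\to B_\infty$ in $C^r$, and the uniform distance between them is at most $Cc_l$. Moreover, $B_l$ does not depend on $b$, and its derivative in $(x,y)$ is at most $C$.
\end{proof}

\section{Decay of Correlations and MLD}\label{sec:stat}

For $a\in\Sp$, let $f_a$ be the map induced by $f$ on $V\times\T^2\times[-1,1]$. Write the points of this space as $(\xi,z)$ with $z=(w,x,y)$.

A \emph{standard curve} is the graph of a $1$-Lipschitz function $z=\gamma(\xi)$, $\xi\in[0,1]$. Let $\nu_\gamma$ be the lift of Lebesgue measure to it. A \emph{standard measure} is an average of measures $\nu_\gamma$. By the Arzel\`a--Ascoli theorem, standard measures form a weakly closed set.

By Proposition~\ref{prop:real}(c), if $m$ is large then $f_a$ maps the part of a standard curve above each interval $[i/m,(i+1)/m]$ onto a standard curve. In particular, $f_a$ preserves the class of standard measures.

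\subsection{Loss of memory}
\begin{prop}\label{prop:loss}
Let $\zeta$ be small. For all $a\in\Sp$, all standard measures $\nu,\nu'$ and all $n\ge0$,
\[
\Big|\int\varphi\circ f_a^n\,d\nu-\int\varphi\circ f_a^n\,d\nu'\Big|\le C_*2^{-n}\|\varphi\|_{\mathrm{Lip}} .
\]
\end{prop}

\begin{proof}
We may assume that $\nu=\nu_\gamma$, $\nu'=\nu_{\gamma'}$, $\|\varphi\|_{\mathrm{Lip}}\le1$ and $n\ge Q$. Extend $\varphi$ to all $y\in\R$ by keeping it constant in $y$ for $y\ge1$ and for $y\le-1$.

Let $L\ge2$ bound the Lipschitz constants of $f_a$ and $F_{l,a}$ in $z$, and of $G_{l,a}$ in $x$. It depends only on $r$. Take the least $l\ge1$ with $2^{J_l}\ge(2L)^n$. Then $J_l\le Cn$. By Proposition~\ref{prop:real}(b), $f_a^n$ is within $L^n2^{-J_l}\le2^{-n}$ of $F_{l,a}^n$. So it suffices to treat
\[
\varphi\circ F_{l,a}^n=\tilde\varphi\circ S_{l,a}^n\circ H_{l,a}^{-1},\qquad\text{where }\tilde\varphi=\varphi\circ H_{l,\sigma^na}.
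\]

By Proposition~\ref{prop:real}(a), \eqref{eq:lin} and \eqref{eq:rho}, there is $\Gamma=2^{C_1n}\ge(2L)^n$ such that:
\begin{itemize}
\item $\tilde\varphi$ is $\Gamma$-Lipschitz.
\item $H_{l,a}^{-1}$ maps the graph of $\gamma$ to the graph of a function $(w,\tilde x,\tilde y)$, where $\tilde x$ is $\Gamma$-Lipschitz and $|\tilde y|\le\Gamma$.
\item The product of $1/q_l$ along any orbit of length $n$ is at most $\Gamma$, and so is the factor $2^{C(n+J_l)}$ in \eqref{eq:Ln}.
\end{itemize}

Let $k=\lfloor n/2\rfloor$, and define
\[
\psi(\xi,x)=\tilde\varphi\big(S^k_{l,\sigma^{n-k}a}(\xi,0,x,0)\big),\qquad\Psi=\psi\circ G_{l,a}^{n-k}.
\]
Under $S_l$, the variables $w$ and $y$ do not influence $(\xi,x)$. Distances in $w$ are contracted by the factor $\kappa_m\le1/m$ at each step. Hence
\[
\big|\tilde\varphi\big(S^n_{l,a}(\xi,w,\tilde x,\tilde y)\big)-\Psi(\xi,\tilde x)\big|\le\Gamma(m^{-k}+\kappa^n\Gamma^2)\le2\Gamma^3\zeta^k .
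\]
The function $\Psi$ is bounded by $1$ and is $\Gamma^2$-Lipschitz in $x$.

We now thicken the curve. Let $s=\Gamma^{-3}$, and let $\phi_2$ be a standard mollifier of radius $s$ on $\T^2$. Let $\phi_1\le2$ be a probability density on $[0,1]$ that vanishes at the endpoints, with $\|\phi_1-1\|_1\le Cs$ and $|\phi_1'|\le C/s$. The probability density $g_\gamma(\xi,x)=\phi_1(\xi)\phi_2(x-\tilde x(\xi))$ on $\T^3$ satisfies
\[
\Big|\int\Psi(\xi,\tilde x(\xi))\,d\xi-\int\Psi g_\gamma\Big|\le C\Gamma^{-1},\qquad\|\nabla g_\gamma\|_2\le C\Gamma^{10}.
\]
The same holds for $\gamma'$. By \eqref{eq:Ln},
\[
\Big|\int\Psi\,(g_\gamma-g_{\gamma'})\Big|\le\|L_{l,a}^{n-k}(g_\gamma-g_{\gamma'})\|_2\le C\Gamma^{11}\zeta^{k}.
\]
The total error is at most $C(2^{-n}+\Gamma^{11}\zeta^{n/3})$. Since $C_1$ depends only on $r$, we may take $\zeta\le2^{-33C_1-3}$, and the result follows.
\end{proof}

By Proposition~\ref{prop:loss}, the limit
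\[
\mu_a=\lim_{n\to\infty}(f^n_{\sigma^{-n}a})_*\nu
\]
exists for every $a$ and does not depend on the standard measure $\nu$. It is standard, and $(f_a)_*\mu_a=\mu_{\sigma a}$. We define the $f$-invariant probability measure
\[
\mu=\int\delta_a\otimes\mu_a\,d\PP(a).
\]
For a Lipschitz function $\varphi$ on $M$, put $\bar\varphi(a)=\int\varphi(a,\cdot)\,d\mu_a$. For every $n$ we have
\[
|\bar\varphi(a)-\bar\varphi(a')|\le C_*\big(2^{-n}+C_*^n\operatorname{dist}(a,a')\big)\|\varphi\|_{\mathrm{Lip}} .
\]
So $\bar\varphi$ is H\"older, with a fixed exponent and with norm at most $C_*\|\varphi\|_{\mathrm{Lip}}$.

\subsection{Martingale approximation}
The solenoid of $\sigma_2$ is a mixing Axiom~A attractor. Hence $(\sigma_2,\PP)$ is exponentially mixing of all orders and has exponential large deviations for H\"older observables, and Lebesgue almost every point of $V$ is generic for $\PP$ \cite{B,Y90}.

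\begin{proof}[Proof of Theorem~\ref{thm:A}(b) and (c)]
By mollification for (b), and by uniform approximation for (c), it suffices to treat observables with $\|\varphi\|_{\mathrm{Lip}}\le1$. Fix $a$ and a standard curve $\gamma$. On $[0,1]$ with Lebesgue measure, consider
\[
X_j(\xi)=\varphi\big(f^j(a,\xi,\gamma(\xi))\big)-\bar\varphi(\sigma^ja).
\]
Let $\cF_k$ be generated by the $m$-adic intervals of length $m^{-k}$. The map $f_a^k$ sends the part of the curve above such an interval onto a standard curve. This and Proposition~\ref{prop:loss} give
\begin{equation}\label{eq:mart}
\|\E(X_j|\cF_k)\|_\infty\le C_*2^{k-j}\ \ (k\le j),\qquad\|X_j-\E(X_j|\cF_k)\|_\infty\le C_*2^{j-k}\ \ (k\ge j).
\end{equation}

For (b), suppose that all the gaps $n_{i+1}-n_i$ are at least $n$. Condition on $\cF_k$ with $k=\lfloor(n_{p-1}+n_p)/2\rfloor$. By \eqref{eq:mart}, up to errors $O(2^{-n/2})$, the first $p-1$ factors are $\cF_k$-measurable and the last has conditional expectation $\bar\varphi_p(\sigma^{n_p}a)$. By induction on $p$,
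\[
\int\prod_i\varphi_i\circ f^{n_i}\,d(\delta_a\otimes\nu_\gamma)=\prod_i\bar\varphi_i(\sigma^{n_i}a)+O(2^{-n/2}),
\]
uniformly in $a$ and $\gamma$. Average over $\gamma$ and $a$, and apply multiple mixing of $(\sigma_2,\PP)$. This proves (b). In particular, $\mu$ is ergodic.

For (c), let $\Sigma_n=\sum_{j<n}X_j$. By \eqref{eq:mart}, $\Sigma_n$ differs by at most $C_*$ from the sum of the martingale differences $\E(\Sigma_n|\cF_{k+1})-\E(\Sigma_n|\cF_k)$, $0\le k<n$. Each of these is bounded by $C_*$. Azuma's inequality gives
\begin{equation}\label{eq:az}
\big|\{|\Sigma_n|>\varepsilon n\}\big|\le C_*e^{-c_*\varepsilon^2n},
\end{equation}
uniformly in $a$ and $\gamma$. Together with large deviations for $\bar\varphi$, this gives exponential large deviations for $\varphi$ with respect to $\mu$. Summing over times $k\ge n$ proves (c).
\end{proof}

\section{Hyperbolicity and the SRB Property}\label{sec:srb}

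Call $a$ \emph{free} if it lies in no column. By \eqref{eq:p}, $\sum_l\PP(\cT_l)\le4\sum_lJ_lp_l<1$. So for $\PP$-almost every $a$, each point of the orbit of $a$ lies in finitely many columns, and $\sigma^{-n}a$ is free for infinitely many $n\ge0$.

Above such a point $a$, the maps $H_l$ and $S_l$ and their full derivatives are independent of $l$ for large $l$. Denote the limits by $H$, $S=S_\infty$, $DH$ and $DS$. By Proposition~\ref{prop:real}, on $W$ above almost every $a$,
\begin{equation}\label{eq:coh}
f=H\circ S\circ H^{-1},\qquad Df=DH\cdot DS\cdot DH^{-1}.
\end{equation}
Above free points, $H$ and $DH$ are the identity. The measure $\hat\mu=H^{-1}_*\mu$ is $S$-invariant and ergodic, with conditional measures $\hat\mu_a=(H_a^{-1})_*\mu_a$.

\begin{lemma}\label{lem:hat}
For almost every $a$, the measure $\hat\mu_a$ is carried by $\{y=0\}$, and its marginal in $(\xi,x)$ has density $g_a$.
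\end{lemma}

\begin{proof}
Let $\nu_0$ be Lebesgue measure in $(\xi,x)$ on $\{w=0,\,y=0\}$. It is standard. If $\sigma^{-n}a$ is free, then $(H_a^{-1})_*(f^n_{\sigma^{-n}a})_*\nu_0=(S^n_{\sigma^{-n}a})_*\nu_0$. This measure is carried by $\{y=0\}$ and has marginal density $L^n_{\infty,\sigma^{-n}a}1$. Let $n\to\infty$ and use Lemma~\ref{lem:dens}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(a)]
By \eqref{eq:rho} and Lemma~\ref{lem:mark}, $\log q_\infty$ is $\hat\mu$-integrable, and $\bar q=\int\log q_\infty\,d\hat\mu\ge-12K\delta\log2>-\frac12$. Along $\{y=0\}$ the cocycle $DS$ is block triangular, and $\log\|DS^{\pm1}\|$ is integrable.

The base contributes the exponents $\log2$ and $\log m$, and four negative exponents. The line $\R\ee$, the quotient $\R^2/\R\ee$ and the $y$-direction contribute, respectively,
\[
\log\lambda+\bar q>0,\qquad-\log\lambda<0,\qquad\log\kappa-\bar q<0 .
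\]
Measurably cohomologous integrable cocycles have the same exponents and corresponding Oseledets splittings. By \eqref{eq:coh}, $\mu$ is hyperbolic with $\dim E^u=3$, and $\ee\in E^u$ almost everywhere above free points. The sum of the positive exponents is $\lambda^+=\log(2m\lambda)+\bar q$.

The $C^r$ endomorphism
\[
G(\theta,\xi,x)=(2\theta,\ m\xi,\ Ah_\infty(x)+\tau(\xi))
\]
of $\T^4$ is a factor of $(S,\hat\mu)$, and hence of $(f,\mu)$. By Lemma~\ref{lem:hat}, the factor measure is absolutely continuous. The function $\log|\det DG|$ is integrable, and the positive exponents of $G$ also sum to $\lambda^+$.

Liu \cite{L} proved that, for a $C^2$ endomorphism of a compact manifold with an absolutely continuous invariant probability, the entropy equals the integrated sum of the positive exponents. Therefore $h_\mu(f)\ge\lambda^+$, and Ruelle's inequality gives equality. For $C^2$ diffeomorphisms this equality is equivalent to the SRB property \cite{LY}.

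Finally, $V\times V\times\T^2\times[-1,1]$ is a trapping region. The conditional measures of Lebesgue measure on it, given $a$, are standard. By \eqref{eq:az}, the Borel--Cantelli lemma and the genericity of almost every $a\in V$, Lebesgue almost every point of this region is generic for $\mu$.
\end{proof}

\section{Lower Bounds for the Tails}\label{sec:slow}

\begin{prop}\label{prop:slow}
Let $Q$ be large and put $n_k=8t_{l_k}$. Then, for all large $k$,
\[
\mu\{J^uf^{n_k}\le2^{-n_k}\}\ge c_*2^{-k}.
\]
\end{prop}

\begin{proof}
Write $l=l_k$ and $n=n_k$, so that $n\le J_l$. For $a$ in the solenoid and $j\in\Z$, let $\theta_j$ be the circle coordinate of $\sigma^ja$. For $2t_l<s\le6t_l$, let $A_s$ be the set of $a$ such that:
\begin{enumerate}[(i)]
\item $\theta_s\in Z_l\setminus2I_{l+1}$;
\item for every $i$, $\theta_j\notin2I_i$ whenever $j\ne s$ and $\operatorname{dist}(j,\{0,s,n\})\le J_i$.
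\end{enumerate}
The sets $A_s$ are pairwise disjoint. By \eqref{eq:p} and \eqref{eq:pair},
\[
\PP(A_s)\ge p_l-4p_{l+1}-\sum_i3(2J_i+1)\cdot48p_ip_l\ge p_l/2 .
\]

Let $a\in A_s$. Then $\sigma^sa$ is quiet. The visit at time $s$ belongs to $U_i$ only for $i\le l$, and its distance from $0$ and from $n$ exceeds $t_l+1$. Together with (ii), this shows that $a$ and $\sigma^na$ are free. Thus $\mu_a=\hat\mu_a$, and $Df^n=DS^n$ above $a$.

By Lemmas~\ref{lem:dens} and~\ref{lem:hat}, with $\mu_a$-probability at least $\frac13-\frac1{10}>\frac15$ the $S$-orbit satisfies $x_1\in[0,\frac13]$ at time $s$. At that time $q_\infty=c_l=2^{-Qn/2}$, by \eqref{eq:rho}. Since $\lambda q_\infty\le6$ at all times,
\[
\|Df^n\ee\|\le6^n\,2^{-Qn/2}\|\ee\| .
\]

The derivative of $f$ is block triangular over the base, with diagonal blocks bounded by $C\Lambda$. Hence $\|Df^n\|\le C_*(C\Lambda)^n$ on the trapping region. Since $\ee\in E^u$ and $\dim E^u=3$,
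\[
J^uf^n\le6^n\,2^{-Qn/2}\,C_*(C\Lambda)^{2n}.
\]
Neither $C$ nor $\Lambda$ depends on $Q$. So if $Q$ is large, this is at most $2^{-n}$ for all large $k$. The set of points obtained has measure at least $4t_l\cdot p_l/10$, which is at least $c_*2^{-k}$ by \eqref{eq:p}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(d) and Theorem~\ref{thm:B}]
Let $\Pi(n)$ be any of the three nonincreasing sequences
\[
\sum_{j\ge n}\Leb_\gamma\{R>j\},\qquad\mld(\log J^uf,\log2,n),\qquad\mu\{f^jz\notin P\text{ for }0\le j\le n\}.
\]
We claim that, for all large $n$,
\begin{equation}\label{eq:Pi}
\mu\{J^uf^n\le2^{-n}\}\le C_*\Pi(\lfloor c_*n\rfloor),
\end{equation}
where the constants may now depend on the tower or on $P$.

For the first sequence this is Lemma~\ref{lem:tower}. For the second it holds because $\int\log J^uf\,d\mu>0$. For the third, suppose that $f^jz\in P$ with $j\le n$. Then $J^uf^n(z)\ge C_*^{-j-1}$, so $J^uf^n(z)\le2^{-n}$ forces $j>c_*n$.

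For large $k$ we have $\lfloor c_*n_{k+1}\rfloor\ge l_{k+1}$. If $l_k\le n<l_{k+1}$, then \eqref{eq:Pi}, Proposition~\ref{prop:slow} and \eqref{eq:lk} give
\[
\Pi(n)\ge\Pi(l_{k+1})\ge c_*2^{-k}\ge c_*k\,\alpha_n .
\]
Hence $\Pi(n)/\alpha_n\to\infty$.
\end{proof}

\appendix
\section{Young towers and the unstable Jacobian}\label{sec:app}

We use Young towers as in \cite{Y98}; see also \cite[Appendix~A]{AMM}. The base is a set $Y$ with product structure, given by continuous families $\Gamma^s$ and $\Gamma^u$ of stable and unstable disks of complementary dimensions. It is partitioned mod~$0$ into sets $Y_i$ on which the integrable return time $R$ is constant, and $F=f^R$ is the return map. We need only the following standard consequences of the definition, for some constant $N\ge1$.
\begin{enumerate}[(T1)]
\item For every $\gamma\in\Gamma^u$ we have $N^{-1}\le\Leb_\gamma(Y)\le N$.
\item If $Z$ is a $k$-cylinder of $F$ and $\gamma\in\Gamma^u$, then $F^k$ maps $Z\cap\gamma$ bijectively (mod~$0$) onto $Y\cap\gamma'$ for some $\gamma'\in\Gamma^u$. Its Jacobian along $\gamma$ varies by a factor of at most $N$ on $Z\cap\gamma$.
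\item The SRB measure $\mu_Y$ of $F$ satisfies $\mu_Y\{R>n\}\le N\Leb_\gamma\{R>n\}$ for all $\gamma\in\Gamma^u$ and all $n$.
\end{enumerate}
The tower $\Delta=\{(z,\ell):z\in Y,\ 0\le\ell<R(z)\}$ carries the tower map $f_\Delta$ and the invariant probability $\mu_\Delta$ proportional to $\mu_Y\times\text{counting}$. It \emph{models} $(f,\mu)$ if the map $\pi(z,\ell)=f^\ell z$ sends $\mu_\Delta$ to $\mu$. In that case the unstable disks are tangent to $E^u$ at $\mu_Y$-almost every point. We do not assume that $R$ is a first return time or that the tower is aperiodic.

\begin{lemma}\label{lem:tower}
Suppose that $f$ is a diffeomorphism of a closed manifold and that a Young tower models $(f,\mu)$. Then there are $C_*,c_*>0$ such that, for all $\gamma\in\Gamma^u$ and all large $n$,
\[
\mu\{J^uf^n\le2^{-n}\}\le C_*\sum_{j\ge c_*n}\Leb_\gamma\{R>j\}.
\]
\end{lemma}

\begin{proof}
By (T1), (T2) and change of variables, $J^uF^k\ge N^{-3}$ almost everywhere, for all $k\ge0$. Choose $L>1$ with $L^{-1}\le J^uf\le L$. If $f_\Delta^n(z,\ell)=(F^kz,\ell')$, then
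\[
J^uf^n(f^\ell z)=\frac{J^uF^k(z)\;J^uf^{\ell'}(F^kz)}{J^uf^\ell(z)}\ge N^{-3}L^{-\ell-\ell'}.
\]
So for large $n$, the inequality $J^uf^n(f^\ell z)\le2^{-n}$ forces $\max\{\ell,\ell'\}\ge c_*n$. By invariance of $\mu_\Delta$, this event has measure at most
\[
2\mu_\Delta\{\ell\ge c_*n\}\le2\sum_{j\ge c_*n}\mu_Y\{R>j\}.
\]
Now apply (T3).
\end{proof}

\end{document}
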